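\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.3in]{geometry}
\usepackage[shortlabels]{enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{maintheorem}{Theorem}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb N}
\newcommand{\C}{\mathbb C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\eps}{\varepsilon}
\newcommand{\her}{\operatorname{her}}
\newcommand{\Rad}{\operatorname{Rad}}
\newcommand{\Aff}{\operatorname{Aff}}

\title{Strict comparison in crossed products by nonamenable groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let a countable nonamenable group act on a separable, simple, unital, infinite dimensional C*-algebra with strict comparison. We show that the reduced crossed product has strict comparison as soon as it is simple. The group need not be exact, the algebra need not be exact or $\mathcal Z$-stable, and the action and the trace simplex are arbitrary. We also show that a crossed product of a tracial selfless C*-algebra by any countable group is selfless if and only if it is simple and has a unique trace.
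\end{abstract}

\maketitle

Selfless C*-algebras were introduced by Robert \cite{robert} as a source of strict comparison, and were used in \cite{AGKP} to prove strict comparison for the reduced C*-algebras of free groups. It is now known that a simple, unital, infinite dimensional C*-algebra with a unique trace is selfless exactly when it has strict comparison \cite{robert2}. Several permanence properties are obtained in \cite{robert}, notably under reduced free products. Here we consider reduced crossed products.

Earlier results of this kind restrict the group, the action, or the algebra. Bell treats finite groups \cite{bell}. Gao, Junge, Kunnawalkam Elayavalli, Patchell and Robert treat approximately inner actions of a large class of nonamenable groups \cite{GJKPR}, and Ohshima treats certain almost periodic actions on exact $\mathcal Z$-stable algebras \cite{ohshima}. Further classes of actions appear in \cite{ABMPS}. For nuclear $\mathcal Z$-stable algebras and amenable actions one has equivariant $\mathcal Z$-stability \cite{gardella,openai}. We prove the following.

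\begin{maintheorem}
Let $A$ be a separable, simple, unital, infinite dimensional C*-algebra with strict comparison. Let a countable group $G$ act on $A$, possibly with a cocycle twist, in such a way that $A\rtimes_rG$ is simple. Suppose that
\begin{enumerate}[(a)]
\item $G$ is nonamenable, or
\item the set of invariant tracial states on $A$ has finitely many extreme points.
\end{enumerate}
Then $A\rtimes_rG$ has strict comparison.
\end{maintheorem}

The theorem applies in particular to non-exact groups, such as those of \cite{osajda}. For these, the method of Matui and Sato \cite{MS} meets an obstacle. That method solves a problem modulo the trace-kernel ideal $J$ and then absorbs the error. When $G$ is not exact, the error need not lie in $J\rtimes_rG$. Our main observation is that it is nevertheless small in the Cuntz semigroup. The error is almost annihilated by a clopen subset of the Furstenberg boundary of $G$, and this lets us treat it as a sparse vector in the sense of compressed sensing \cite{kashin,CT}.

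Section \ref{prelim} collects preliminaries, and Section \ref{coefficients} deals with the comparison of elements of $A$ inside the crossed product. In Section \ref{onetrace} we compare elements up to an error that is small for one invariant trace. This uses Popa's free independence theorem \cite{popa}, together with free circular elements as in Haagerup's work on quasitraces \cite{haagerup}. In Section \ref{alltraces} we use nonamenability to average over the invariant traces. The use of disjoint boundary sets there is in the spirit of Powers' averaging and of Ozawa's work \cite{ozawa}. The theorem is proved in Section \ref{proof}.

We do not settle the best known problem in this area, which asks whether every C*-simple group has a selfless reduced C*-algebra \cite[Problem XCI]{STW}. That is the case $A=\C$, whereas our proof depends on dividing the unit of $A$. Our argument also leaves out amenable groups with infinitely many extremal invariant traces.

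\section{Preliminaries on comparison and boundaries}\label{prelim}

Throughout, $A$ and $G$ are as in the theorem, and $B=A\rtimes_rG$ is simple. Conditions (a) and (b) are assumed only where stated. The canonical unitaries satisfy $u_gau_g^*=\alpha_g(a)$ and $u_gu_h\in U(A)u_{gh}$. We write $T(A)$ for the tracial states and $T^G\subseteq T(A)$ for the invariant ones. Every $\rho\in T(B)$ restricts to an element of $T^G$.

Traces are extended to matrices without normalization, and $d_\tau(a)=\lim_n\tau(a^{1/n})$. A simple unital C*-algebra has \emph{strict comparison} if $a\precsim b$ whenever $a,b$ are positive matrices over it, $b\ne0$, and $d_\tau(a)<d_\tau(b)$ for all tracial states $\tau$. In the absence of traces this means pure infiniteness.

By a \emph{cutoff} of $a\geq 0$ we mean an element $\phi(a)$, where $0\le\phi\le1$ is continuous and $\phi(0)=0$. Note that $\tau\mapsto\tau(\phi(a))$ is continuous and affine, and that these functions increase to $d_\tau(a)$.

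We represent $B$ faithfully on a Hilbert space $\cH$. For a positive matrix $a$ over $B$, we write $\cH_a$ for the closure of its range. We write $a\hookrightarrow b$ if some contraction $y\in\overline{bM_\infty(B)}$ is isometric on $\cH_a$. The following standard facts will be used without comment (see \cite{rordam}).
\begin{itemize}
\item If $a\le b+\eps$, then $(a-\eps)_+\precsim b$.
\item If $a\precsim b$ and $\eps>0$, then $(a-\eps)_+\hookrightarrow(b-\sigma)_+$ for some $\sigma>0$. If the comparison takes place in $A$, then $y$ can be taken over $A$.
\item If some $y\in\overline{bM_\infty(B)}$ is bounded below on $\cH_a$, then $a\precsim b$.
\item If $\pi$ is a surjective homomorphism and $\pi(a)\precsim\pi(b)$, then for every $\eps>0$ there is a positive $k\in\ker\pi$ with $(a-\eps)_+\precsim b\oplus k$.
\end{itemize}
By Glimm's lemma, every nonzero hereditary subalgebra of $A$ or $B$ contains nonzero positive elements of uniformly small rank. Since $T(A)$ is a Choquet simplex when it is nonempty, $\Aff(T(A))$ has the Riesz decomposition property. We also need the following result of Thiel, which uses only that $A$ is simple, unital and infinite dimensional.

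\begin{theorem}[{\cite[Theorem A]{thiel}}]\label{ranks}
Suppose that $T(A)\neq\emptyset$. For every strictly positive $f\in\Aff(T(A))$ and $\eta>0$ there is $d\in M_\infty(A)_+$ with $|d_\tau(d)-f(\tau)|\le\eta$ for all $\tau\in T(A)$.
\end{theorem}

Let $\partial$ be the Furstenberg boundary of $G$. It is a totally disconnected, minimal, strongly proximal $G$-space. Its point stabilizers are amenable, and the kernel of the action is the amenable radical $\Rad(G)$ \cite{BKKO}. If $G$ is nonamenable, then $\partial$ has no isolated points. We regard $B$ as a subalgebra of $(A\otimes C(\partial))\rtimes_rG$, and take the latter to act faithfully on $\cH$. It will matter that $C(\partial)$ \emph{commutes with $A$}.

\begin{lemma}\label{boundary}
\begin{enumerate}[(i)]
\item Let $U\subseteq\partial$ be nonempty and clopen, and let $\theta>0$. There is a list $s_1,\dots,s_n\in G$ such that $|\{l:s_l\xi\notin U\}|\le\theta n$ for all $\xi\in\partial$.
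\item If $\rho\in T(B)$, $a\in A$ and $g\notin\Rad(G)$, then $\rho(au_g)=0$.
\item Suppose that $G$ is nonamenable. Given matrices $z_{ij}$ over $B$, for $1\le i,j\le N$, and $\eta>0$, there are nonempty clopen sets $U_1,\dots,U_N$ with $\|1_{U_i}z_{ij}1_{U_j}\|<\eta$ for $i\ne j$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Every probability measure on $\partial$ has a translate that is almost concentrated on $U$. By the Hahn--Banach theorem, some convex combination of translates of $1_U$ is greater than $1-\theta$ everywhere. Take rational coefficients.

(ii) This is due to Bryder and Kennedy \cite{BK}. Choose $U$ with $gU\cap U=\emptyset$, so that $y=au_g$ satisfies $1_Uy1_U=0$. With $s_l$ as in (i), the Cauchy--Schwarz inequality gives $\|\frac1n\sum_lu_{s_l}^*yu_{s_l}\|\le2\sqrt\theta\,\|y\|$.

(iii) Approximate the $z_{ij}$ by elements supported on a finite set $F\subset G$. Choose points with $\xi_i\notin F\xi_j$ for $i\ne j$, and take small neighborhoods of them.
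\end{proof}

The list in (i) may be repeated, so $n$ can be taken to be a large multiple of any given number. The next lemma is the restricted isometry property of Gaussian matrices.

\begin{lemma}\label{rip}
For every $L\ge1$ there are $\theta>0$ and $k_0\in\N$ such that, for $k\ge k_0$ and $m\le Lk$, some real $k\times m$ matrix $\Phi$ satisfies:
\begin{enumerate}[(i)]
\item $\frac12\|\zeta\|\le\|\Phi\zeta\|\le2\|\zeta\|$ if $\zeta$ has at most $\theta k$ nonzero coordinates;
\item $(\sqrt{m/k}-2)\|\zeta\|\le\|\Phi^*\zeta\|\le(\sqrt{m/k}+2)\|\zeta\|$ for all $\zeta\in\C^k$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take independent $N(0,1/k)$ entries and apply the bounds on singular values in \cite[Theorem II.13]{DS}. Condition (ii) fails with probability at most $2e^{-k/2}$. For $\theta\le1/16$, condition (i) fails on a given support with probability at most $2e^{-k/32}$. There are at most $(eL/\theta)^{\theta k}$ supports, so a small $\theta$ will do.
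\end{proof}

We shall apply (i) in the following form. If $\beta\in M_m(C(\partial))$ is a diagonal projection of rank at most $\theta k$ at every point, then
\begin{equation}\label{sparse}
\tfrac14\beta\le\beta\Phi^*\Phi\beta\le4\beta .
\end{equation}

\section{Comparison of coefficients}\label{coefficients}

\begin{lemma}\label{dominate}
For every nonzero $b\in B_+$ there is a nonzero $d\in A_+$ with $d\precsim b$.
\end{lemma}

\begin{proof}
Let $G_0$ be the normal subgroup that acts by inner automorphisms. For $g\in G_0$, write $u_g=w_gc_g$ with $w_g\in U(A)$ and $c_g\in A'\cap B$. The algebra $C_1=C^*(c_g:g\in G_0)$ is normalized by every $u_t$, and $A\rtimes_rG_0=A\otimes C_1$. Let $E_0$ be the faithful expectation of $B$ onto this subalgebra.

Choose a pure state $\phi$ on $A$ with $c=(\phi\otimes\mathrm{id})E_0(b)\ne0$, and rescale so that $\|c\|=1$. Excise $\phi$ and apply Kishimoto's lemma \cite[Lemmas 1.1 and 3.2]{kishimoto} to finitely many outer $\alpha_g$. This gives $e\in A_+$ of norm one with $\|ebe-e^2c\|<1/4$. Thus $d_1c_1\precsim b$, where $d_1=(e^2-\frac12)_+$ and $c_1=(c-\frac12)_+$ are nonzero.

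Some finite sum $\sum_ku_{t_k}^*c_1u_{t_k}$ is invertible. Otherwise a state on $B$ would vanish on every $u_t^*c_1u_t$. Since $c_1$ commutes with $A$, it would then vanish on the ideal generated by $c_1$, which is all of $B$. Choose pairwise orthogonal nonzero positive elements $e_k\in\her_A(d_1)$. As $A$ is simple, there is a nonzero $d\in A_+$ with $\alpha_{t_k}(d)\precsim e_k$ in $A$ for all $k$. Then
\[
d\sim d\sum_ku_{t_k}^*c_1u_{t_k}\precsim\bigoplus_k\alpha_{t_k}(d)c_1\precsim\bigoplus_ke_kc_1\precsim d_1c_1\precsim b.\qedhere
\]
\end{proof}

For $f\in\Aff(T(A))$ and $s\in G$, put $(s\cdot f)(\tau)=f(\tau\circ\alpha_s)$. The same formula gives the rank function of $\alpha_s(d)$ in terms of that of $d$.

\begin{lemma}\label{invariant}
Let $d,e\in M_\infty(A)_+$, with $e\ne0$. If $d_\tau(d)<d_\tau(e)$ for all $\tau\in T^G$, then $d\precsim e$ in $B$.
\end{lemma}

\begin{proof}
We may assume that $T(A)\ne\emptyset$. Let $\eps>0$. Using cutoffs and compactness, choose $f,g\in\Aff(T(A))$ such that
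\[
d_\tau((d-\eps)_+)\le f(\tau),\qquad 0<g(\tau)\le d_\tau(e)\qquad(\tau\in T(A)),
\]
and $f<g$ on $T^G$. We claim that $f$ is a finite sum $\sum_sf_s$, with $f_s\ge0$ and $\sum_ss\cdot f_s<g$.

If not, the Hahn--Banach theorem gives $\tau\in T(A)$ such that $\sum_sf_s(\tau\circ\alpha_s)\ge g(\tau)$ for every such decomposition of $f$. Extend $f$ and $g$ homogeneously to the lattice cone of bounded traces. By the Riesz--Kantorovich formula, $\sigma_F=\bigwedge_{s\in F}\tau\circ\alpha_s$ satisfies $f(\sigma_F)\ge g(\tau)$ for every nonempty finite $F\subset G$. The $\sigma_F$ decrease to an invariant trace $\sigma\le\tau$, and $f(\sigma)\ge g(\tau)>0$. So $\sigma\ne0$ and $f(\sigma)\ge g(\sigma)$, a contradiction.

By Theorem \ref{ranks}, choose $e_s$ with rank function slightly larger than $f_s$. Strict comparison in $A$ gives $(d-\eps)_+\precsim\bigoplus_se_s$ and $\bigoplus_s\alpha_s(e_s)\precsim e$. Finally, $e_s\sim\alpha_s(e_s)$ in $B$.
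\end{proof}

If $T^G=\emptyset$, these two lemmas show that $1\precsim b$ for every nonzero $b\in B_+$. So $B$ is purely infinite, and the theorem holds. \emph{From now on we assume that $T^G\ne\emptyset$.}

\section{Comparison at one trace}\label{onetrace}

Fix $\tau\in T^G$ and a free ultrafilter $\omega$ on $\N$. Put $N=\pi_\tau(A)''$ and $M=N^\omega$. These von Neumann algebras are of type II$_1$, though not necessarily factors. We call a projection in $M$ \emph{scalar} if its center-valued trace is a scalar. Scalar projections of equal trace are equivalent, and $G$ preserves the set of scalar projections.

Let $\cN$ be the von Neumann crossed product of $N$ by $G$. Put $C=N'\cap\cN$, and let $E\colon\cN\to C$ be the trace-preserving expectation. Since $E(x)$ lies in the $\|\cdot\|_2$-closed convex hull of the $U(N)$-conjugates of $x$, we have $E(Nu_g)\subseteq Nu_g$. Thus $E$ maps $N\rtimes_rG$ onto the C*-algebra $C_0=C\cap(N\rtimes_rG)$. Moreover, $E$ commutes with $\operatorname{Ad}u_g$. By faithfulness of the traces, $M\rtimes_rG$ is a C*-subalgebra of $\cN^\omega$.

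We use Popa's theorem in the following form \cite[Theorem 0.1]{popa}. Let $N$ be a subalgebra of a II$_1$ factor $P$ that does not intertwine into $N'\cap P$. For every separable subspace of $P^\omega\ominus(N'\cap P)^\omega$, there is a diffuse abelian subalgebra of $N^\omega$ that is free from it relative to $(N'\cap P)^\omega$.

\begin{lemma}\label{circular}
There are $c_1,c_2,\ldots\in M$ such that, in a faithful representation of $C^*(\cN,c_1,c_2,\dots)$, we have $c_i=T_i+S_i^*$ with
\[
T_i^*xT_j=S_i^*xS_j=\delta_{ij}E(x)\qquad(x\in\cN).
\]
\end{lemma}

\begin{proof}
Let $P=\cN*L(\mathbb Z)$, and let $E_Z$ be the center-valued trace of $N$. Choose $v\in U(N)$ with $E_Z(v^k)=0$ for $k\ne0$. By Bessel's inequality, $\|E_Z(v^ka)\|_2\to0$ for all $a\in N$.

The space $C\cap Nu_g$ equals $Z(N)c$ for a partial isometry $c$, and $E(au_g)=E_Z(au_gc^*)c$ for $a\in N$. It follows that $\|E(xv^ky)\|_2\to0$ for all $x,y\in\cN$. Since $v^k\to0$ weakly, we also have $\|E_{\cN}(xv^ky)\|_2\to0$ if $x$ or $y$ lies in $P\ominus\cN$. Hence $N'\cap P=C$, and $N$ does not intertwine into $C$.

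Popa's theorem gives a Haar unitary $w\in M$ that is free from $\cN$ over $C$. The algebras $w^k\cN w^{-k}$ are then free over $C$. Let $s$ be a standard semicircular element of a unital II$_1$ subfactor of $N$. The elements $s_k=w^ksw^{-k}\in M$, for $k\geq 1$, form an $\cN$-valued semicircular system with covariance $\delta_{kl}E$. Put $c_i=(s_{2i}+\sqrt{-1}\,s_{2i+1})/\sqrt2$ and use the Fock space representation \cite{shlyakhtenko}.
\end{proof}

\begin{proposition}\label{fibre}
Let $p,r\in N\rtimes_rG$ be positive contractions, with $r$ full. Suppose that $\rho(p)<\rho(r)$ for all tracial states $\rho$ on $N\rtimes_rG$. If $a\in(N\rtimes_rG)_+$ and $pa=a$, then $a\precsim r$ in $M\rtimes_rG$.
\end{proposition}

\begin{proof}
Put $P=E(p)$ and $R=E(r)$. Suppose that a state $\phi$ on $C_0$ vanishes on every $u_t^*Ru_t$. Then $\phi(E(z^*rz))=0$ for all $z\in U(N)u_t$ and all $t$, which contradicts fullness. So there is a finite set $F$ for which
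\[
R'=\frac1{|F|}\sum_{t\in F}u_t^*Ru_t
\]
is invertible.

If $\phi$ is a $G$-invariant state on $C_0$, then $\phi\circ E$ is a trace, so $\phi(R'-P)>0$. By the Hahn--Banach theorem, there are $\kappa>0$ and finitely many selfadjoint $x_g\in C_0$ such that
\[
P+\kappa+\sum_gu_gx_gu_g^*\le R'+\sum_gx_g=:Z.
\]
Adding scalars, we may assume that $x_g\ge0$. Put $a_g=u_gx_g^{1/2}Z^{-1/2}$. Then
\[
\sum_ga_g^*a_g=1-Z^{-1/2}R'Z^{-1/2},\qquad \sum_ga_gZa_g^*\le Z-(P+\kappa),
\]
and the first sum has norm $\lambda<1$. Let $W$ range over the words of length less than $K$ in the $a_g$, including the empty word. Telescoping gives
\[
\sum_WW^*Z^{-1/2}R'Z^{-1/2}W\ge1-\lambda^K,\qquad\sum_WW(P+\kappa)W^*\le Z.
\]
Enumerate the elements $|F|^{-1/2}u_tZ^{-1/2}W$, for $t\in F$, as $z_1,z_2,\dots$. They are products of elements of $C_0$ and unitaries $u_g$, so $E(z_i^*rz_i)=z_i^*Rz_i$. Since $P\le(P+\kappa)/(1+\kappa)$, we obtain
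\[
\sum_iE(z_i^*rz_i)\ge1-\lambda^K,\qquad\sum_iz_iPz_i^*\le\frac1{1+\kappa}.
\]
Let $y=\sum_iz_ic_i\in M\rtimes_rG$. For a vector $\xi$ with $p\xi=\xi$, Lemma \ref{circular} gives
\[
\|r^{1/2}y\xi\|\ge\Big\|r^{1/2}\sum_iz_iT_i\xi\Big\|-\Big\|\sum_iz_iS_i^*p^{1/2}\Big\|\,\|\xi\|
\ge\Big(\sqrt{1-\lambda^K}-\frac1{\sqrt{1+\kappa}}\Big)\|\xi\|.
\]
For large $K$ the constant is positive, and hence $a\precsim r$.
\end{proof}

We now return to $B$. Let $J$ be the kernel of the surjection $\ell^\infty(A)\to M$, and put
\[
Q=\big(\ell^\infty(A)\rtimes_rG\big)/(J\rtimes_rG).
\]
This algebra is generated by $M$ and the $u_g$, and it contains $B$. Let $I$ be the kernel of the natural map $q\colon Q\to M\rtimes_rG$. If $G$ is exact, then $I=0$. In general, the next lemma shows that the elements of $I$ are small.

\begin{lemma}\label{ghost}
Let $x\in I$ be a positive contraction and let $e\in M$ be a nonzero scalar projection. Let $L\ge4$ be an integer and let $\eta>0$. There are a projection $f\in M$ with $\tau(f)=\tau(e)/L$ and an element $v\in eQf$ such that
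\[
v^*v\ge(\sqrt L-2)^2f,\qquad\|x^{1/2}v\|\le2+\eta .
\]
If $e=1$, we may also arrange that $(x-\eta)_+\precsim f$ in $Q$.
\end{lemma}

\begin{proof}
Define $\tilde Q$ in the same way as $Q$, but with $\ell^\infty(A)\otimes C(\partial)$ and $J\otimes C(\partial)$. An approximate unit of $J$ is an approximate unit for both of the ideals involved. So $Q\subseteq\tilde Q$, and $C(\partial)$ commutes with $M$ in $\tilde Q$.

Let $\sigma>0$. We first find a nonempty clopen set $U\subseteq\partial$ with
\begin{equation}\label{annihilate}
\|x^{1/2}1_U\|<2\sigma .
\end{equation}
Choose $z=\sum_{g\in F}z_gu_g$, with $F$ finite and $z_g\in M$, such that $\|z-x^{1/2}\|<\sigma$. Then $\|q(z)\|<\sigma$. Choose $U$ so that each $g\in F^{-1}F$ either fixes $U$ pointwise or satisfies $gU\cap U=\emptyset$. The subgroup $H$ that fixes $U$ pointwise is amenable. If $y$ is the part of $z^*z$ supported on $H$, then $1_Uz^*z1_U=1_Uy1_U$. By amenability of $H$,
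\[
\|y\|_Q\le\|y\|_{M\rtimes_rH}\le\|q(z^*z)\|<\sigma^2.
\]
This proves \eqref{annihilate}.

Take $\theta$ and $k_0$ from Lemma \ref{rip}. By Lemma \ref{boundary}(i), choose $s_1,\dots,s_n$, with $n=Lk$ and $k\ge k_0$, such that
\[
|\{l:s_l\xi\notin U\}|\le\theta k\qquad(\xi\in\partial).
\]
Choose $n\times n$ matrix units $e_{ij}\in M$ with $\sum_ie_{ii}=e$. The projections $e_{ll}$ and $\alpha_{s_l}(e_{11})$ are scalar and have the same trace. So there are $w_l\in M$ such that $v_l=w_lu_{s_l}$ satisfies $v_l^*v_l=e_{11}$ and $v_lv_l^*=e_{ll}$. With $\Phi$ the $k\times n$ matrix of Lemma \ref{rip}, put
\[
f=\sum_{i\le k}e_{ii},\qquad v=\sum_{i\le k}\sum_{l\le n}\Phi_{il}\,v_le_{1i}.
\]
Then $v^*v=\sum_{i,j}(\Phi\Phi^*)_{ij}e_{ij}$. This gives the lower bound on $v^*v$, and also $\|v\|\le\sqrt L+2$.

Let $\beta=e(1-1_U)$. Since $1_U$ commutes with the $w_l$,
\[
v_l^*\beta v_{l'}=\delta_{ll'}\,e_{11}(1-1_{s_l^{-1}U}).
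\]
Thus, in the matrix units $v_lv_{l'}^*$, the projection $\beta$ is diagonal, with at most $\theta k$ nonzero entries at each point of $\partial$. By \eqref{sparse},
\[
\tfrac14\beta\le\beta vv^*\beta\le4\beta .
\]
Together with \eqref{annihilate}, this gives $\|x^{1/2}v\|\le2+2\sigma(\sqrt L+2)$. If $e=1$, then $\|x^{1/2}-x^{1/2}\beta\|<2\sigma$. For $\sigma$ small in terms of $L$ and $\eta$, it follows that $x\le4x^{1/2}vv^*x^{1/2}+\eta$. Hence $(x-\eta)_+\precsim vv^*\precsim f$.
\end{proof}

\begin{proposition}\label{local}
Let $\tau\in T^G$.
\begin{enumerate}[(i)]
\item Let $a,b\in B_+$ satisfy $d_\rho(a)<d_\rho(b)$ for all $\rho\in T(B)$. For all $\eps,\delta>0$ there is $h\in M_\infty(A)_+$ with $(a-\eps)_+\precsim b\oplus h$ and $d_\tau(h)<\delta$.
\item Let $K\in\N$, and let $b\in B$ be a positive contraction with $\rho(b)>1/K$ for all $\rho\in T(B)$. There is a positive contraction $e\in A$ with $e\precsim b$ and $\tau(e)>1/(100K)$.
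\end{enumerate}
\end{proposition}

\begin{proof}
Nonzero elements of $B$ are full in $N\rtimes_rG$, and traces on $N\rtimes_rG$ restrict to traces on $B$.

(i) Apply Proposition \ref{fibre} to cutoffs of $a$ and $b$. This gives $(a-\eps/5)_+\precsim b$ in $M\rtimes_rG$. Hence $(a-2\eps/5)_+\precsim b\oplus x$ in $Q$ for some contraction $x\in I_+$. By Lemma \ref{ghost}, $(a-3\eps/5)_+\precsim b\oplus f$ in $Q$, where $f\in M$ is a projection with $\tau(f)<\delta$.

Let $\tilde f\in\ell^\infty(A)_+$ lift $f$. In $\ell^\infty(A)\rtimes_rG$ we then have
\[
(a-4\eps/5)_+\precsim b\oplus\tilde f\oplus k
\]
for some positive $k\in J\rtimes_rG$. Every $(k-\sigma)_+$, with $\sigma>0$, is Cuntz below an element of $J_+$. So there are $j\in J_+$ and $\sigma>0$ such that
\[
(a-\eps)_+\precsim b\oplus(\tilde f-\sigma)_+\oplus(j-\sigma)_+ .
\]
This relation holds in each coordinate $n$. Along $\omega$, the rank at $\tau$ of the last two summands has limit at most $\tau(f)$. Take a suitable coordinate.

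(ii) Let $p\in N$ be a scalar projection of trace $1/K$. Every tracial state on $N$ takes the value $1/K$ on $p$. So $p\precsim b$ in $M\rtimes_rG$, by Proposition \ref{fibre}. Choose $y\in Q$ with $\|q(y^*by)-p\|<1/2$, and put $x=(p-y^*by-\frac12)_+\in I$. Apply Lemma \ref{ghost} to $x$ and $p$, with $L=64$ and $\eta=1$. We get
\[
v^*y^*byv\ge\tfrac12v^*v-v^*xv\ge18f-9f .
\]
So $f\precsim b$ in $Q$, where $\tau(f)=1/(64K)$.

Lift $f$ to a positive contraction $\tilde f$, and choose $z$ with $z^*bz-\tilde f\in J\rtimes_rG$. For a suitable positive contraction $j\in J$,
\[
\|(1-j)(z^*bz-\tilde f)(1-j)\|<1/10 .
\]
Then $((1-j)\tilde f(1-j)-\frac1{10})_+$ is Cuntz below $b$, and its image in $M$ is $\frac9{10}f$. Again take a suitable coordinate.
\end{proof}

\section{From one trace to all traces}\label{alltraces}

In this section $G$ is nonamenable. The coefficients $h$ and $e$ in Proposition \ref{local} depend on $\tau$, and we need to form averages of them. Both averaging arguments use the following construction.

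Suppose that we are given $f_1,\dots,f_N\in\Aff(T(A))$ with $0<f_j\le m$, a number $\eta>0$, and nonempty clopen sets $U_1,\dots,U_N\subseteq\partial$. Take $\theta$ and $k_0$ from Lemma \ref{rip} for $L=\max(1,N/\eta)$. By Lemma \ref{boundary}(i), there are $n\ge k_0/\eta$ and elements $s_{jl}\in G$, indexed by $\Lambda=\{1,\dots,N\}\times\{1,\dots,n\}$, such that
\begin{equation}\label{bad}
|\{(j,l)\in\Lambda:s_{jl}\xi\notin U_j\}|\le\theta\eta n\qquad(\xi\in\partial).
\end{equation}
Each function $\frac1ns_{jl}^{-1}\cdot f_j$ lies between $0$ and $m/n$. By repeated Riesz decomposition, there are $g_X\ge0$ in $\Aff(T(A))$, for $X\subseteq\Lambda$, with
\[
\sum_Xg_X=\frac mn,\qquad\sum_{X\ni(j,l)}g_X=\frac1ns_{jl}^{-1}\cdot f_j .
\]
By Theorem \ref{ranks}, choose $a_X\in M_\infty(A)_+$ with rank function very close to $g_X$. Put
\[
D_j=\bigoplus_l\bigoplus_{X\ni(j,l)}\alpha_{s_{jl}}(a_X).
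\]
We can arrange that, for all $\tau\in T(A)$,
\begin{equation}\label{slots}
|d_\tau(D_j)-f_j(\tau)|<\eta,\qquad\sum_Xd_\tau(a_X)\le\frac{2m}n .
\end{equation}
For $\tau\in T^G$ we also have
\begin{equation}\label{mass}
\sum_X|X|\,d_\tau(a_X)=\sum_jd_\tau(D_j).
\end{equation}

The unitaries $u_{s_{jl}}$, followed by a permutation of the summands, define a unitary matrix over $B$. It restricts to a unitary operator
\[
\Omega\colon\bigoplus_X\ell^2(X)\otimes\cH_{a_X}\longrightarrow\bigoplus_j\cH_{D_j}.
\]
Define a projection $\beta$ by $1-\beta=\Omega^*\big(\bigoplus_j1_{U_j}\big)\Omega$. On the copy of $\cH_{a_X}$ indexed by $(j,l)\in X$, it acts as $1-1_{s_{jl}^{-1}U_j}$.

Suppose that $k_X\ge\eta n$ is an integer. Then $k_X\ge k_0$ and $|X|\le Lk_X$, so Lemma \ref{rip} provides a matrix $\Phi_X\colon\ell^2(X)\to\C^{k_X}$. By \eqref{bad}, the estimate \eqref{sparse} holds for $\Phi_X$ and the $X$-block of $\beta$. We write $\Phi=\bigoplus_X\Phi_X\otimes1$.

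\begin{proposition}\label{small}
For every nonzero $d\in A_+$ there is $\delta>0$ with the following property: if $x\in B_+$ and $d_\rho(x)<\delta$ for all $\rho\in T(B)$, then $x\precsim d$.
\end{proposition}

\begin{proof}
Let $\kappa=\inf_{\tau\in T(A)}d_\tau(d)>0$. Choose a nonzero $d_0\in A_+$ whose rank is everywhere less than $\kappa/200$. Put $\delta=\inf_\tau d_\tau(d_0)$. Let $x$ be as in the statement, let $\eps>0$, and put $x_0=(x-\eps)_+$.

For each $\tau\in T^G$, apply Proposition \ref{local}(i) with $b=d_0$. We obtain $h'\in M_\infty(A)_+$ and $\sigma>0$ such that $x_0\hookrightarrow(h'-\sigma)_+$ and $d_\tau(h')<\kappa/100$. After cutting $h'$ down, we may assume that its rank function is bounded by some $f\in\Aff(T(A))$ with a uniform gap, and that $f(\tau)<\kappa/100$.

By the Hahn--Banach theorem, an average of finitely many of these functions $f$ is less than $\kappa/100$ on all of $T^G$. Allowing repetitions, we get $N>400$ and, for $1\le j\le N$, elements $h_j=(h_j'-\sigma_j)_+$ and functions $f_j\le m$ such that, for all sufficiently small $\eta$,
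\[
x_0\hookrightarrow h_j,\qquad d_\tau(h_j')+\eta<f_j(\tau)\ \text{ on }T(A),\qquad\frac1N\sum_jf_j<\frac\kappa{100}\ \text{ on }T^G.
\]
Fix such an $\eta$ with $(64+4m)\eta<\kappa/3$.

Let $y_j$ implement $x_0\hookrightarrow h_j$. By Lemma \ref{boundary}(iii), choose the sets $U_j$ so that the matrix $(1_{U_i}y_iy_j^*1_{U_j})_{ij}$ has norm at most $4$. Then
\begin{equation}\label{bessel}
\sum_j\|1_{U_j}y_j\xi\|^2\le4\|\xi\|^2 .
\end{equation}
Carry out the construction above, with $k_X=\lceil64|X|/N+\eta n\rceil$. Note that $\|\Phi\|\le2+\sqrt N/8$. By \eqref{slots} and strict comparison in $A$, we have $h_j\hookrightarrow D_j$ through a contraction $t_j$ over $A$. This contraction commutes with $1_{U_j}$.

For a unit vector $\xi\in\cH_{x_0}$, put $\zeta=\Omega^*(t_jy_j\xi)_j$. Then $\|\zeta\|=\sqrt N$, and $\|(1-\beta)\zeta\|\le2$ by \eqref{bessel}. Hence
\[
\|\Phi\zeta\|\ge\tfrac12\|\beta\zeta\|-2\|\Phi\|\ge\tfrac12(\sqrt N-2)-4-\tfrac14\sqrt N=\tfrac14\sqrt N-5>0 .
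\]
The map $\xi\mapsto\Phi\zeta$ is given by a matrix in $\overline{eM_\infty(B)}$, where $e=\bigoplus_Xa_X^{\oplus k_X}$. Thus $x_0\precsim e$.

For $\tau\in T^G$, \eqref{slots} and \eqref{mass} give
\[
d_\tau(e)\le\frac{64}N\sum_j(f_j(\tau)+\eta)+2\eta n\cdot\frac{2m}n<\kappa .
\]
So $e\precsim d$, by Lemma \ref{invariant}. Since $\eps$ was arbitrary, $x\precsim d$.
\end{proof}

\begin{proposition}\label{large}
For every $\gamma>0$ there is a nonzero $d\in A_+$ with the following property: if $b\in B$ is a positive contraction and $\rho(b)>\gamma$ for all $\rho\in T(B)$, then $d\precsim b$.
\end{proposition}

\begin{proof}
Fix an integer $K>1/\gamma$, and choose a nonzero $d\in A_+$ whose rank is everywhere less than $1/(40000K)$. Let $b$ be as in the statement. By Proposition \ref{local}(ii) and the Hahn--Banach theorem, there are nonzero positive contractions $e_1,\dots,e_N\in A$ such that
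\[
e_j\hookrightarrow b,\qquad\frac1N\sum_j\tau(e_j)>\frac1{100K}\quad(\tau\in T^G).
\]
Let $y_j$ implement $e_j\hookrightarrow b$. By Lemma \ref{boundary}(iii), choose the $U_j$ so that $\|1_{U_i}y_i^*y_j1_{U_j}\|\le1/(2N)$ for $i\ne j$.

Put $f_j(\tau)=\tau(e_j)/2$ and $m=1$. Choose $\eta>0$ smaller than every value of every $f_j$, and also smaller than $1/(10^6K)$. Carry out the construction above. Put $k_X=\lfloor|X|/(100N)\rfloor$ if this number is at least $\eta n$. Otherwise put $k_X=0$ and omit the block $\Phi_X$. Let $e=\bigoplus_Xa_X^{\oplus k_X}$. For $\tau\in T^G$,
\[
d_\tau(e)\ge\frac1{100N}\sum_j(f_j(\tau)-\eta)-4\eta>\frac1{40000K}.
\]
So $d\precsim e$, by Lemma \ref{invariant}. It remains to show that $(e-\sigma)_+\precsim b$ for every $\sigma>0$.

By \eqref{slots}, $D_j\precsim e_j$ in $A$. So $(D_j-\sigma)_+\hookrightarrow e_j$ through a contraction $t_j$ over $A$. Let $Y$ be the row $(y_1t_1,\dots,y_Nt_N)$ composed with $\Omega$. It is a matrix in $\overline{bM_\infty(B)}$, and $\|Y\|\le\sqrt N$.

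For a unit vector $\xi\in\cH_{(e-\sigma)_+}$, put $\zeta=\Phi^*\xi$. By Lemma \ref{rip}(ii) and \eqref{sparse},
\[
\|\zeta\|\ge10\sqrt N-2,\qquad\|\beta\zeta\|\le2 .
\]
The $j$-th component of $\Omega(1-\beta)\zeta$ lies in $\cH_{(D_j-\sigma)_+}$ and in the range of $1_{U_j}$. The operator $t_j$ maps it isometrically into $\cH_{e_j}$, and it remains in the range of $1_{U_j}$. By the choice of the $U_j$, we get $\|Y(1-\beta)\zeta\|\ge\frac12\|(1-\beta)\zeta\|$. Therefore
\[
\|Y\Phi^*\xi\|\ge\tfrac12(10\sqrt N-4)-2\sqrt N\ge1 ,
\]
as required.
\end{proof}

The point of Proposition \ref{large} is that $d$ depends only on $\gamma$. This allows an iteration at a geometric rate.

\begin{proposition}\label{tracial}
Let $a,b\in B_+$ satisfy $d_\rho(a)<d_\rho(b)$ for all $\rho\in T(B)$. For all $\eps,\delta>0$ there is $x\in B_+$ such that $(a-\eps)_+\precsim b\oplus x$ and $d_\rho(x)<\delta$ for all $\rho\in T(B)$.
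\end{proposition}

\begin{proof}
Choose cutoffs $p_0,p_1,\dots$ and $p$ of $a$ such that
\[
p_0(a-\eps)_+=(a-\eps)_+,\qquad p_{i+1}p_i=p_i=pp_i .
\]
By compactness, there are a cutoff $r$ of $b$ and $\gamma>0$ with $\rho(r)>\rho(p)+2\gamma$ for all $\rho$. Let $d$ be given by Proposition \ref{large} for $\gamma$. Fix a nonzero $d_1=(d-\sigma)_+$, with $\sigma>0$, and $K\in\N$ with $Kd_\tau(d_1)>1$ for all $\tau\in T(A)$. For a contraction $v$, put
\[
\Delta_\rho(v)=\rho(p_0(1-v^*v)).
\]

\emph{Claim.} Let $i\ge1$ and $\eta>0$, and let $v\in\overline{bB}$ be a contraction with $vp_i=v$. Then there is a contraction $v'\in\overline{bB}$ with $v'p_{i+1}=v'$ and
\[
\Delta_\rho(v')\le\Big(1-\frac\gamma{2K}\Big)\Delta_\rho(v)+\eta\qquad(\rho\in T(B)).
\]

Put $a'=1-|v|$ and $b'=1-|v^*|$. Since $\rho(|v^*|)=\rho(|v|)\le\rho(p)$, the element $b_1=r^{1/2}b'r^{1/2}$ satisfies $\rho(b_1)>2\gamma$. By Proposition \ref{large}, $d_1\hookrightarrow(b_1-\gamma)_+$ through a contraction $V_0\in B$. Then $V=r^{1/2}V_0$ lies in $\overline{bB}$ and satisfies
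\[
V^*b'V\ge\gamma V_0^*V_0 .
\]

Let $t_1,\dots,t_K\in G$, to be chosen below. By strict comparison in $A$, there are $z_k\in\overline{\alpha_{t_k}^{-1}(d_1)A}$ with $\sum_kz_k^*z_k=1$. Put
\[
z=\sum_ku_{t_k}z_k,\qquad w=K^{-1/2}Vzp_i,\qquad c=b'^{1/2}wa'^{1/2},\qquad v'=v+c.
\]
Then $z\in\overline{d_1B}$ and $\|w\|\le1$. Also $v'\in\overline{bB}$ and $v'p_{i+1}=v'$. Moreover, $v'$ is a contraction, because
\[
\begin{pmatrix}1&v'\\v'^*&1\end{pmatrix}=\begin{pmatrix}|v^*|&v\\v^*&|v|\end{pmatrix}+\begin{pmatrix}b'&c\\c^*&a'\end{pmatrix}\ge0 .
\]
Put $y=a'^{1/2}p_0a'^{1/2}$ and $y'=p_ia'^{1/2}p_0v^*b'^{1/2}V$. These do not depend on the $t_k$. Since $p_iy=y$ and $V_0^*V_0z=z$, we have
\begin{align*}
\Delta_\rho(v)-\Delta_\rho(v')&=\rho(w^*b'wy)+2K^{-1/2}\operatorname{Re}\rho(zy')\\
&\ge\frac\gamma K\rho(z^*zy)-2|\rho(zy')| .
\end{align*}

Approximate $y$ and $y'$ by elements supported on a finite set $F\subset G$. As $G/\Rad(G)$ is infinite, we can choose the $t_k$ so that the sets $t_kF$ and $t_k^{-1}t_lF$, for $k\ne l$, are disjoint from $\Rad(G)$. The $z_k$ are contractions in $A$, whatever the $t_k$ are. So by Lemma \ref{boundary}(ii), we can make $\rho(zy')$ and $\rho(z^*zy)-\rho(y)$ as small as we wish, uniformly in $\rho$. Finally, $1-v^*v\le2a'$ gives $\rho(y)\ge\Delta_\rho(v)/2$. This proves the claim.

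Start with $v=0$ and apply the claim repeatedly, with $\eta$ small. We obtain a contraction $v\in\overline{bB}$ such that $x_0=p_0^{1/2}(1-v^*v)p_0^{1/2}$ satisfies $\rho(x_0)<\delta/2$ for all $\rho$. Put $x=(x_0-\frac12)_+$. Then $d_\rho(x)<\delta$. Since $p_0\le p_0^{1/2}v^*vp_0^{1/2}+x+\frac12$, we get
\[
(a-\eps)_+\precsim(p_0-\tfrac12)_+\precsim b\oplus x .\qedhere
\]
\end{proof}

\section{Proof of the theorem and consequences}\label{proof}

\begin{proof}[Proof of the theorem]
The case $T^G=\emptyset$ was settled in Section \ref{coefficients}. The hypotheses pass to $M_m(A)$, and $M_m(B)=M_m(A)\rtimes_rG$. So it suffices to consider $a,b\in B_+$ with $d_\rho(a)<d_\rho(b)$ for all $\rho\in T(B)$. Fix $\eps>0$ and put $a_1=(a-\eps)_+$. By compactness, there is $\gamma>0$ with $d_\rho(a_1)+\gamma<d_\rho(b)$ for all $\rho$.

We first set aside a small part of $b$. Choose $c\in\her(b)_+$ of norm one whose rank is everywhere less than $\gamma$. Let $c'$ be a cutoff of $c$ that acts as a unit on $(c-\frac12)_+$, and put $b'=(1-c')b(1-c')$. Then $b'$ and $(c-\frac12)_+$ are orthogonal elements of $\her(b)$, and
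\[
d_\rho(b')\ge d_\rho(b)-d_\rho(c)>d_\rho(a_1).
\]
By Lemma \ref{dominate}, there is a nonzero $d\in A_+$ with $d\precsim(c-\frac12)_+$. Thus $b'\oplus d\precsim b$. It remains to show that $(a_1-\eps)_+\precsim b'\oplus d$.

In case (a), this follows from Propositions \ref{tracial} and \ref{small}.

In case (b), let $\tau$ be the average of the finitely many extreme points of $T^G$. Every element of $T^G$ is bounded by a fixed multiple of $\tau$. So Proposition \ref{local}(i) gives $h\in M_\infty(A)_+$ with $(a_1-\eps)_+\precsim b'\oplus h$ and $d_{\tau'}(h)<d_{\tau'}(d)$ for all $\tau'\in T^G$. Then $h\precsim d$, by Lemma \ref{invariant}.
\end{proof}

\begin{corollary}
Under the hypotheses of the theorem, $A\rtimes_rG$ is pure. It has stable rank one if $A$ has an invariant tracial state, and it is purely infinite otherwise.
\end{corollary}

\begin{proof}
A unital, simple, nonelementary C*-algebra with strict comparison by traces is pure \cite[Corollary B]{thiel}. A separable, simple, stably finite, pure C*-algebra has stable rank one \cite{lin}.
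\end{proof}

\begin{corollary}
Let $(A,\tau)$ be a separable selfless C*-probability space, with $\tau$ a trace. Let any countable group $G$ act on $A$. Then $A\rtimes_rG$ is selfless with respect to its canonical trace if and only if it is simple and has a unique tracial state. This is so, in particular, if every $g\ne1$ acts on $\pi_\tau(A)''$ by an outer automorphism.
\end{corollary}

\begin{proof}
By \cite[Theorem 3.1]{robert}, a tracial selfless C*-algebra is simple and infinite dimensional, and has a unique trace and strict comparison. This gives necessity, and shows that case (b) of the theorem applies to $A$. The converse of that result \cite[Theorem 1.1]{robert2} then gives sufficiency.

For the last assertion, the crossed product is simple by \cite{kishimoto}. Every trace on it restricts to $\tau$ on $A$. For $g\ne1$, averaging over $U(A)$ makes $au_g$ small in $\|\cdot\|_2$, since $C=\C$ in the notation of Section \ref{onetrace}. So every trace vanishes on $au_g$.
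\end{proof}

In Lemma \ref{ghost}, the algebra $M$ supplies matrix units that commute with the boundary. A reduced group C*-algebra has no such subalgebra in general, and so the following question is left open.

\begin{question}
Does the theorem hold for $A=\C$? Equivalently, is the reduced C*-algebra of every nontrivial countable C*-simple group selfless?
\end{question}

\end{document}
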